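\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\projdim}{proj\,dim}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{Thm}{\bf Theorem}[section]
\newtheorem{Lem}[Thm]{\bf Lemma}
\newtheorem{Cor}[Thm]{\bf Corollary}
\newtheorem{Prob}[Thm]{\bf Problem}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{\bf Remark}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\title{Note on the maximal shifts of Koszul algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R=S/I$ be a Koszul algebra over a field $K$, and let $t_i$ be the
largest degree of a minimal $i$-th syzygy of $R$ over the polynomial ring
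$S$. We characterize the initial sequences $(t_1,\ldots,t_n)$ which occur
when $R$ is Cohen-Macaulay. They are exactly those given by the homology of
a free graded-commutative DG algebra whose variables of homological degree
$i$ have internal degree $i+1$, and each of them occurs for an Artinian
Gorenstein algebra. We use this to find the optimal bounds for $t_i$ under
the Green-Lazarsfeld conditions $N_2$ and $N_3$. The answer depends on the
field. For instance, a Koszul algebra with $N_3$ and $t_9=14$ exists if and
only if $\chara(K)=3$.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a field, $R$ a standard graded commutative $K$-algebra and
$S=\Sym(R_1)$. The maximal shifts and the partial regularities of $R$ are
$$
t_i(R)=\sup\{j\colon \Tor^S_i(R,K)_j\neq 0\}
\quad\text{and}\quad
\reg_i(R)=\max\{t_l(R)-l\colon l\leq i\}.
$$
If $R$ is Cohen-Macaulay, then the maximal shifts increase strictly, so that
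$t_i(R)=i+\reg_i(R)$ for $i\leq\projdim(R)$ (see \cite[Lemma 5.1]{ACI2}).
The algebra $R$ is {\it Koszul} if $K$ has a linear resolution over $R$. It
has property $N_q$ if $\reg_q(R)\leq 1$.

Backelin and Kempf showed that $t_i(R)\leq 2i$ for every Koszul algebra (see
\cite{ACI1}), and complete intersections of quadrics attain this bound.
Avramov, Conca and Iyengar found the following refinements in \cite{ACI2}.

\begin{Thm}\label{aci}
Let $R$ be a Koszul algebra and $t_i=t_i(R)$.
\begin{enumerate}
\item Suppose that $R$ is Cohen-Macaulay, $a,b\geq1$, $a+b\leq\projdim(R)$
and $\binom{a+b}{a}\neq0$ in $K$. Then $t_{a+b}\leq t_a+t_b+1$, and for
$b=1$ one has $t_{a+1}\leq t_a+2$.
\item If $R$ has property $N_q$, then, outside finitely many
characteristics,
\begin{equation}\label{acibound}
t_i\leq i+2\left\lfloor\frac{i}{q+1}\right\rfloor+
\begin{cases}0&\text{if } q+1 \text{ divides } i,\\
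1&\text{otherwise.}\end{cases}
\end{equation}
\end{enumerate}
\end{Thm}

The Koszul hypothesis is essential. McCullough and Seceleanu \cite{MS}
constructed quadratic Gorenstein algebras for which $t_2$ is arbitrarily
large. We refer to \cite{Co} for a survey. Theorem \ref{aci} gives necessary
conditions only, and it leaves the following problem open.

\begin{Prob}\label{problem}
Which sequences occur as the first $n$ maximal shifts of a Cohen-Macaulay
Koszul algebra, or as the first $n$ partial regularities of an arbitrary
one? In particular, what is the largest value $\tau_q(i)$ of $t_i(R)$ among
the Koszul $K$-algebras $R$ with property $N_q$?
\end{Prob}

As far as we know, the function $\tau_q$ has not been determined for any
$q\geq2$.

We call a DG algebra $C=K[X]$ a {\it linear model} if it is the free
strictly graded-commutative algebra on a set $X=X_1\sqcup X_2\sqcup\cdots$,
where $X_i$ is a finite set of variables of homological degree $i$ and
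internal degree $i+1$, and if its differential preserves internal degrees.
We put
$$
\reg_i(C)=\max\{j-l\colon H_l(C)_j\neq0,\ l\leq i\}.
$$
In characteristic $0$ the linear models are the cochain algebras of the Lie
superalgebras $\bigoplus_{w\geq2}\g_w$ with $\g_w$ finite dimensional of
parity $w$. For every Koszul algebra $R$ there is a linear model with
homology $\Tor^S(R,K)$; see \cite{FL} and \cite[Section 4]{ACI2}. The models
which arise in this way are very special. Our main result says that this
makes no difference for the first question of Problem \ref{problem}.

\begin{Thm}\label{main}
Let $K$ be any field and let $r_1,\ldots,r_n$ be positive integers. The
following statements are equivalent:
\begin{enumerate}
\item There is a Koszul $K$-algebra $R$ with $\reg_i(R)=r_i$ for
$i=1,\ldots,n$.
\item There is an Artinian Gorenstein Koszul $K$-algebra $R$ with
$t_i(R)=i+r_i$ for $i=1,\ldots,n$.
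\item There is a linear model $C$ over $K$ with $\reg_i(C)=r_i$ for
$i=1,\ldots,n$.
\end{enumerate}
\end{Thm}

Condition (iii) is effective. It leads to the following answers to the
second question.

\begin{Thm}\label{sharp}
Let $K$ be any field and $i\geq1$.
\begin{enumerate}
\item $\tau_2(i)=i+\lceil i/2\rceil$.
\item $\tau_3(i)=i+\lceil i/2\rceil$ if $i\in\{1,5\}$, or if $\chara(K)=3$
and $i\equiv1 \bmod 4$. In all other cases $\tau_3(i)=i+\lfloor i/2\rfloor$.
\item The bound \eqref{acibound} holds in every characteristic. It equals
$\tau_q(i)$ if $q$ is odd and $q+1$ divides $i$. If $\chara(K)=p>0$ and
$q=2p-3$, then it equals $\tau_q(i)$ for all $i$.
\end{enumerate}
\end{Thm}

By (ii) the set of sequences in Theorem \ref{main} depends on the
characteristic. Hence no list of numerical conditions describes it over all
fields at once.

Section \ref{gor} contains the proof of Theorem \ref{main}. One of its
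lemmas adapts a step in R\"omer's proof of the multiplicity bound in codimension $2$
\cite[Section 2]{Ro}. There an algebra is exchanged for a simpler one over a
smaller polynomial ring, and the maximal shifts of the two are compared by
adjoining the missing variables to a Koszul complex one at a time. We use
this comparison in the opposite direction. The simpler object is a DG
algebra with prescribed shifts, and we build a ring from it at the cost of
many new variables. The statement we obtain is analogous to the theorem of
Kan and Thurston \cite{KT} on the homology of aspherical spaces. Theorem
\ref{sharp} is proved in Section \ref{lin}.

\section{Realization by Gorenstein algebras}\label{gor}
In this section we construct a Gorenstein Koszul algebra from an arbitrary
linear model.

All complexes carry a homological and an internal degree. The word
``degree'' alone refers to the internal one, and bidegrees list the
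homological degree first. DG algebras are graded-commutative with respect to
the homological degree. A DG algebra $\Lambda$ is {\it connected} if it is
concentrated in nonnegative bidegrees and its part of degree $0$ is $K$. We
apply $\Tor$ only to objects which are concentrated in nonnegative bidegrees
and finite dimensional in each degree. For such a DG module $N$ let
\begin{align*}
t^\Lambda_i(N)&=\sup\{j\colon\Tor^\Lambda_i(N,K)_j\neq0\},\\
\reg^\Lambda_i(N)&=\sup\{t^\Lambda_l(N)-l\colon l\leq i\}.
\end{align*}

The first lemma is the comparison from \cite{Ro}, in the form which we need.

\begin{Lem}\label{adjoin}
Let $T=K[y_1,\ldots,y_k]\subseteq S=K[y_1,\ldots,y_{k'}]$ be standard graded
polynomial rings and let $N$ be a complex of graded $S$-modules. Then
$\reg^S_i(N)\leq\reg^T_i(N)$ for all $i$. Equality holds if multiplication
by each of $y_{k+1},\ldots,y_{k'}$ on $N$ is null-homotopic over $S$.
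\end{Lem}
\begin{proof}
It suffices to treat $k'=k+1$. Write $H_l(k;N)$ for the Koszul homology of
$N$ with respect to $y_1,\ldots,y_k$. There is an exact sequence
$$
H_l(k;N)_{j-1}\overset{y_{k+1}}{\longrightarrow}H_l(k;N)_j\to
H_l(k+1;N)_j\to H_{l-1}(k;N)_{j-1}.
$$
Its last three terms give the inequality. If $y_{k+1}$ is null-homotopic,
then the first map is zero. Hence the second one is injective, which gives
the reverse inequality.
\end{proof}

Let $\Lambda$ be a connected DG algebra. We call a module over the
underlying algebra of $\Lambda$ {\it linear} if, for every $p$, the $p$-th
module in its minimal free resolution is generated in bidegrees of the form
$(l,l+p)$.

\begin{Lem}\label{filter}
Let $N$ and $L$ be DG modules over a connected DG algebra $\Lambda$.
\begin{enumerate}
\item $\Tor^\Lambda(N,L)$ vanishes in every bidegree in which
$\Tor^\Lambda(N,K)\otimes_K H(L)$ vanishes.
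\item If the underlying module of $N$ is linear, then $t_i^\Lambda(N)\leq i$
for all $i$.
\end{enumerate}
\end{Lem}
\begin{proof}
For (i) filter $L$ by degree. The factors are complexes on which $\Lambda$
acts through $K$, and their homologies add up to $H(L)$. For (ii) filter the
normalized bar construction by the number of bars. The resulting spectral
sequence starts from $\Tor$ over the underlying algebra, and a generator of
bidegree $(l,l+p)$ in step $p$ has total homological degree $l+p$. Both
filtrations are finite in each degree.
\end{proof}

For a graded object $N$ let $N^{(d)}$ be the sum of its components of
degrees $kd$, where the component of degree $kd$ is given degree $k$. For a
graded algebra $D$ and $0\leq r<d$ let $V_r(D)=D(r)^{(d)}$. We need the
following extension of a theorem of Green \cite{Gr}, which holds over any
field.

\begin{Thm}[{Bruns-Conca-R\"omer \cite[Corollary 2.5, Lemma 4.1]{BCR}}]
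\label{green}
Let $D$ be a Koszul algebra and $T=\Sym(D_d)$. Then
$\Tor_i^T(V_r(D),K)_{i+k}=0$ whenever $kd+r\geq i+d$.
\end{Thm}

For the rest of the section we fix a linear model $C=K[X]$ and an integer
$n\geq1$. Let $C^w$ be the part of $C$ of internal degree $w$. From now on
we call $w$ the {\it weight}, and we regard $C^w$ as a finite complex of
vector spaces of degree $0$. For $w\geq1$ it is concentrated in homological
degrees $l$ with $w/2\leq l\leq w-1$. Put
$$
m=2n+1,\qquad d=2m^2,\qquad e=d-m-n.
$$
These numbers satisfy $mn\leq e<d<me$ and $m(m+n+1)\leq d-2n$.

For $s=1,\ldots,m$ let $P_s$ be a polynomial ring in $e$ variables
$x_{s1},\ldots,x_{se}$ modulo their squares. It is a self-injective Koszul
algebra with socle in degree $e$. We set
$$
D=P_1\otimes\cdots\otimes P_m,\qquad Q=D^{(d)},\qquad T=\Sym(D_d).
$$
Let $I_s$ be the $P_s$-dual of the minimal free resolution of $K$, twisted
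by $-m$. Its term of homological degree $-l$ is free and generated in degree
$m-l$. Its homology is spanned by a single element $z_s$ of bidegree
$(0,e+m)=(0,d-n)$. Consider the DG algebra
$$
J=\bigotimes_{s=1}^m(P_s\ltimes I_s)=\bigoplus_{w=0}^m J^w,
$$
where $J^w$ is the sum of the products with exactly $w$ factors $I_s$. The
$D$-module $J^w_{-l}$ is free and generated in degree $wm-l$. By the
K\"unneth formula the inclusion of the subalgebra
$$
Z=D[z_1,\ldots,z_m]/(z_s^2,\ z_sx_{s\nu}\colon 1\leq s\leq m,\
1\leq\nu\leq e)
$$
into $J$ is a quasi-isomorphism. Write $Z^w=Z\cap J^w$ and define
$$
E=\bigoplus_{w=0}^m E^w,\quad E^w=C^w\otimes J^w,\qquad
G=\Big(\bigoplus_{w=0}^m C^w\otimes Z^w\Big)^{(d)}.
$$
Then $G\subseteq E^{(d)}$ is a quasi-isomorphism of DG algebras, and
\begin{equation}\label{exact}
E^0=D,\qquad H_l(E^w)=0\ \text{ for } w\geq1 \text{ and } l\leq0.
\end{equation}

Let $B$ be the ring of cycles of homological degree $0$ in $E^{(d)}$. Let
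$A\subseteq E^{(d)}$ be the DG subalgebra with $A_0=B$, with $A_l=E_l^{(d)}$
for $l\geq1$, and with $A_l=0$ for $l<0$. For $w\geq1$ and $l\geq0$ the free
$D$-module $E^w_l$ is generated in degrees between $wm-w+1$ and $wm$. Thus
$A$ is a finite dimensional connected DG algebra, and $G\subseteq A$ is a
quasi-isomorphism. The projection to weight $0$ is a homomorphism $A\to Q$,
and through it we view every $Q$-module as a DG module over $A$ and over
$G$.

Finally we pass to an idealization, as in \cite{MSS} and \cite{MS}. With
$(-)^\vee$ denoting the graded $K$-dual, let
$$
\Omega=B^\vee(-m)\qquad\text{and}\qquad R=B\ltimes\Omega .
$$
The commutative ring $R$ is Artinian and Gorenstein by
\cite[Theorem 3.3.6]{BH}. We shall see that $G$ has the required homological
properties and that they are transferred along $R\to B\subseteq A$. The
first step is a variant of the Koszul filtrations of \cite{CTV}.

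\begin{Lem}\label{koszulfiltration}
We have $t_i^A(K)\leq i$ and $t^A_i(V_r(D))\leq i$ for all $i$ and all
$0\leq r<d$.
\end{Lem}
\begin{proof}
We may replace $A$ by $G$. By Lemma \ref{filter}(ii) we may then forget the
differential and show that these modules are linear.

The algebra $C\otimes Z$ has three kinds of variables: those in $X$, the
$z$'s and the $x$'s. They commute up to sign, and all further relations are
quadratic monomials. Since $mn<d$, a basis of $G$ consists of the nonzero
monomials which, for some $w,k\geq0$, have an $X$-part of weight $w$, have
$w$ factors $z$, and have $wn+kd$ factors $x$. We call such a monomial a
{\it letter} if it is a product of $d$ factors $x$, or if its $X$-part is a
single variable and $k=0$. Every letter has a bidegree of the form
$(l,l+1)$. Every monomial $\mu\neq1$ of $G$ is divisible in $C\otimes Z$ by
a letter, and the quotient by any such letter lies in $G$.

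For a set $Y$ of variables let $\pp_Y$ be the ideal of $G$ spanned by the
monomials which involve a variable from $Y$. We claim that $\pp_Y$ has a
finite filtration whose factors have the form $G/\pp_{Y'}$, shifted by the
bidegree of a letter.

Order the variables so that the three kinds follow each other as listed
above, and so that within each kind the members of $Y$ come first. Write
letters as increasing words and order them lexicographically. Let $v(\mu)$
be the first letter dividing $\mu$. It is formed from the first variable in
$X$ occurring in $\mu$, if there is one, and from the required numbers of
the first $z$'s and $x$'s of $\mu$. In particular it contains the first
variable of each kind occurring in $\mu$. Hence $\mu\in\pp_Y$ if and only if
$v(\mu)\in\pp_Y$.

For a letter $v$ the monomials $\mu\in\pp_Y$ with $v(\mu)\leq v$ span an
ideal, and these ideals filter $\pp_Y$. The factor at $v$ is zero if
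$v\notin\pp_Y$. Otherwise it has the basis $\{\mu\colon v(\mu)=v\}$. Let
$Y'$ consist of the following variables:
\begin{itemize}
\item those which annihilate $v$;
\item those which precede a variable of the same kind occurring in $v$;
\item all of $X$, if $v$ involves no variable from $X$.
\end{itemize}
For a monomial $\mu'$ of $G$ we have $v\mu'\neq0$ and $v(v\mu')=v$ if and
only if $\mu'$ involves no variable from $Y'$. So the factor at $v$ is
generated by $v$ and has the annihilator $\pp_{Y'}$. This proves the claim.

For $p\geq1$ we have $\Tor_p(G/\pp_Y,K)\cong\Tor_{p-1}(\pp_Y,K)$ over the
underlying algebra of $G$. Induction on $p$ now shows that all the modules
$G/\pp_Y$ are linear. The field $K$ is one of them. We filter $V_r(D)$ in
the same way, letting $v(\mu)$ be the product of the first $r$ variables of
a monomial $\mu\in V_r(D)$. The factors are modules $G/\pp_{Y'}$ with
$X\subseteq Y'$, generated in bidegree $(0,0)$. Hence $V_r(D)$ is linear.
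\end{proof}

We call a finitely generated graded $D$-module {\it small} if it has a free
resolution $F$ such that, for all $l$, the module $F_l$ is generated in
degrees $g$ with $1\leq g\leq l+d-2n$.

\begin{Lem}\label{small}
Let $N$ be a small $D$-module. Then $t_i^A(N^{(d)})\leq i+1$ for all $i$,
and $\reg_n^T(N^{(d)})\leq1$.
\end{Lem}
\begin{proof}
The complex $F^{(d)}$ resolves $N^{(d)}$. We have
$D(-g)^{(d)}=V_r(D)(-k)$ with $k=\lceil g/d\rceil$ and $r=kd-g$. The
summands of $F_l^{(d)}$ satisfy $k\leq l+1$, so the first assertion follows
from Lemma \ref{koszulfiltration}. For $l\leq n$ they satisfy $k=1$ and
$r\geq n$. In this case $\reg_n^T(V_r(D))\leq0$ by Theorem \ref{green},
which gives the second assertion.
\end{proof}

\begin{Lem}\label{pieces}
Each of the $R$-modules $\Omega$ and $A_l$, $l\geq1$, has a finite
filtration with factors of the form $N^{(d)}$, where $N$ is small and $R$
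acts through $Q$.
\end{Lem}
\begin{proof}
The ideal $\Omega$ annihilates all these modules. The elements of $B$ of
positive weight raise the weight on $A_l$ and lower it on $\Omega$. Hence we
can filter by weight. For $A_l$ this gives the modules $N=E^w_l$ with
$w\geq1$. They are free and generated in degrees between $1$ and $m^2$, so
they are small.

For $\Omega$ we get $N=W^\vee(-md)$, where $W$ is the module of cycles in
$E^w_0$ and $0\leq w\leq m$. By \eqref{exact} the sequence
$0\to W\to E^w_0\to E^w_{-1}\to\cdots$ is exact. Since $D^\vee\cong D(me)$,
its dual yields a free resolution of $N$ with $F_l=(E^w_{-l})^\vee(-md)$.
The module $E^w_{-l}$ is generated in degrees $wm-l-h$ with $0\leq h\leq m$.
Therefore $F_l$ is generated in the degrees
$$
md-me-(wm-l-h)=m(m+n-w)+l+h.
$$
These lie between $1$ and $l+m(m+n+1)\leq l+d-2n$.
\end{proof}

In particular $\Omega$ is concentrated in positive degrees, and $R_0=K$. We
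can now prove the realization theorem.

\begin{Thm}\label{realize}
The Artinian Gorenstein algebra $R$ is standard graded and Koszul, and
$$
t_i(R)=i+\max\{1,\reg_i(C)\}\quad\text{for } i=1,\ldots,n.
$$
\end{Thm}
\begin{proof}
Let $L$ be the mapping cone of $R\to A$. It contains $\Omega$, placed in
homological degree $1$, as a subcomplex. The quotient is quasi-isomorphic to
the complex $A/B$, whose terms are the $A_l$ with $l\geq1$. So by Lemma
\ref{pieces}, for every connected graded ring $\Lambda$ mapping to $R$,
\begin{equation}\label{cone}
t_i^\Lambda(L)\leq\sup\{t^\Lambda_l(N^{(d)})\colon l<i,\ N\text{ small}\}.
\end{equation}

We first show that $R$ is Koszul. For a $Q$-module $U$ we have
$U\otimes^{\bf L}_RK\simeq U\otimes_A^{\bf L}(A\otimes_R^{\bf L}K)$. Thus
Lemma \ref{filter}(i) gives
\begin{equation}\label{change}
t_l^R(U)\leq\max\{t_{l-h}^A(U)+t^R_h(A)\colon 0\leq h\leq l\}.
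\end{equation}
We prove $t_i^R(A)\leq i$ by induction on $i\geq0$. Suppose that
$t_h^R(A)\leq h$ for all $h<i$. Then \eqref{change} and Lemma \ref{small}
show that $t_l^R(N^{(d)})\leq l+1\leq i$ for all $l<i$ and all small $N$.
Hence $t_i^R(L)\leq i$ by \eqref{cone}. The exact sequence
$$
\Tor_i^R(R,K)\to\Tor_i^R(A,K)\to\Tor_i^R(L,K)
$$
completes the induction. Now \eqref{change} with $U=K$ and Lemma
\ref{koszulfiltration} give $t_i^R(K)\leq i$ for all $i$. So $R$ is
generated in degree $1$ and is Koszul.

Next let $S=\Sym(R_1)$, which contains $T$. By Lemmas \ref{adjoin} and
\ref{small} we have $\reg_n^S(N^{(d)})\leq1$ for all small $N$. Then
\eqref{cone} gives $t_i^S(L)\leq i$ for $i\leq n+1$, and therefore
\begin{equation}\label{iso}
\Tor_i^S(R,K)_j\cong\Tor^S_i(A,K)_j\quad\text{for } i\leq n
\text{ and } j\geq i+2.
\end{equation}

The ring $S$ arises from $T$ by adjoining variables which lie in $\Omega$ or
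have positive weight in $B$. The former act as zero on $A$. The latter are
boundaries in $A$ by \eqref{exact}, so they act null-homotopically. Lemma
\ref{adjoin} yields
\begin{equation}\label{down}
\reg_i^S(A)=\reg_i^T(A)=\reg_i^T(G).
\end{equation}

It remains to compute the last number. As a complex of $T$-modules,
$$
G=\bigoplus_{w=0}^m C^w\otimes U^w(-w),\quad\text{where}\quad
U^w=\bigoplus_{\substack{\sigma\subseteq\{1,\ldots,m\}\\|\sigma|=w}}
V_{wn}\Big(\bigotimes_{s\notin\sigma}P_s\Big).
$$
Hence $\Tor^T(G,K)=\bigoplus_w H(C^w)\otimes\Tor^T(U^w,K)(-w)$. Theorem
\ref{green} and Lemma \ref{adjoin} show that $\reg_n^T(U^0)\leq1$ and that
$\reg_n^T(U^w)\leq0$ for $w\geq1$. If $H_l(C^w)\neq0$ and $l\leq n$, then
$w\leq2n<m$. In this case $U^w$ is nonzero in degree $0$, because
$wn\leq e$. It follows that
$$
\max\{1,\reg_i^T(G)\}=\max\{1,\reg_i(C)\}\quad\text{for } i\leq n.
$$
The ring $R$ is Artinian with $\projdim(R)\geq\dim_K D_d\geq n$. Thus
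$t_i(R)-i=\reg_i(R)\geq1$ for $i=1,\ldots,n$, and the assertion follows from
\eqref{iso} and \eqref{down}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{realize} shows that (iii) implies (ii). Artinian rings are
Cohen-Macaulay, so (ii) implies (i). Let $R$ be Koszul and let $S[X]$ be a
minimal model of $R$ over $S$. Its variables of homological degree $i$ have
degree $i+1$, and $C=K\otimes_SS[X]$ has the homology $\Tor^S(R,K)$; see
\cite[7.2.6]{Av} and the proof of \cite[Theorem 4.1]{ACI2}. Thus (i) implies
(iii).
\end{proof}

\section{Algebras with linear syzygies}\label{lin}
In this section we prove Theorem \ref{sharp}. By Theorems \ref{main} and
\ref{realize},
\begin{equation}\label{tau}
\tau_q(i)=i+\max\{\reg_i(C)\colon C\text{ a linear model with }
\reg_q(C)\leq1\}.
\end{equation}
So we only have to study linear models. We return to their original
bigrading. When $C$ is understood we write $\rho_i=\reg_i(C)$, $H_i=H_i(C)$
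and $H_{i,j}=H_i(C)_j$. Note that $C_{i,j}$ is spanned by products of $j-i$
variables, and that the variables in $X_1$ and $X_2$ are cycles.

The following lemma is a characteristic free version of the estimate behind
\cite[Corollary 3.3]{ACI2}.

\begin{Lem}\label{product}
Let $C$ be a linear model.
\begin{enumerate}
\item If $a,b\geq1$ and $j-a-b>\rho_{a-1}+\rho_{b-1}+1$, then
$H_{a+b,j}\subseteq H_aH_b$.
\item $\rho_{a+b+1}\leq\rho_a+\rho_b+1$ for all $a,b\geq0$.
\end{enumerate}
\end{Lem}
\begin{proof}
(i): The module $K$ is linear over the free graded-commutative algebra
$K[X]$. Hence $t_i^C(K)\leq i$ for all $i$. Let $N\subseteq C$ be the DG
ideal which consists of the cycles in $C_a$ and of all $C_i$ with $i>a$.
Then $H(C/N)=\bigoplus_{i<a}H_i$, and Lemma \ref{filter}(i) gives
$$
t_i^C(N)=t_{i+1}^C(C/N)\leq i+1+\rho_{a-1}\quad\text{for } i\geq1.
$$
A choice of cycles representing a basis of $H_a$ defines a map
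$H_a\otimes C\to N$. It induces isomorphisms on $H_a(-)$ and on
$\Tor_a^C(-,K)$. Let $L$ be its cone. Then $\Tor_i^C(L,K)$ is zero for
$i\leq a$ and equals $\Tor_i^C(N,K)$ for $i>a$. Applying Lemma
\ref{filter}(i) to $H(L)=\Tor^C(L,C)$, we get $H_{a+b}(L)_j=0$ for the given
values of $j$. Now (i) follows from the exact sequence
$H_a\otimes H_b\to H_{a+b}\to H_{a+b}(L)$.

(ii): We have $\rho_0=0$ and $\rho_1\leq1$. So (i) for the pair $(a,1)$
gives $\rho_{a+1}\leq\rho_a+1$, which is the case $b=0$. For $b\geq1$ we
apply (i) to the pair $(a+1,b)$ and obtain
$$
\rho_{a+b+1}\leq
\max\{\rho_{a+b},\ \rho_{a+1}+\rho_b,\ \rho_a+\rho_{b-1}+1\}.
$$
The assertion follows by induction on $b$.
\end{proof}

\begin{Cor}\label{charfree}
Theorem \ref{aci} holds without any assumption on the characteristic.
\end{Cor}
\begin{proof}
Take a linear model with the homology $\Tor^S(R,K)$. Part (i) follows from
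$\rho_{a+b}\leq\rho_a+\rho_{b-1}+1$. If $\rho_q\leq1$, then
\begin{equation}\label{step}
\rho_{i+q+1}\leq\rho_i+2\quad\text{for all } i\geq0,
\end{equation}
and this gives part (ii).
\end{proof}

For $q=2$ and $q=3$ the bound \eqref{acibound} can be improved.

\begin{Lem}\label{n2}
If $\rho_2\leq1$, then $\rho_i\leq\lceil i/2\rceil$ for all $i$.
\end{Lem}
\begin{proof}
It is enough to show $\rho_{2k}\leq k$. Suppose that this is known up to
some $k\geq1$. Then $\rho_3\leq2$, $\rho_{2k-1}\leq k$ and
$\rho_{2k+1}\leq k+1$. We apply Lemma \ref{product}(i) to the pair
$(3,2k-1)$. It shows that $H_{2k+2,j}$ is contained in
$H_{3,5}H_{2k-1,3k-1}$ whenever $j-(2k+2)\geq k+2$. The space $H_{3,5}$ is
spanned by products $xu$ with $x\in X_1$ and $u\in X_2$, and
$xH_{2k-1,3k-1}\subseteq H_{2k,3k+1}=0$. Hence $\rho_{2k+2}\leq k+1$.
\end{proof}

The exception in the next lemma has the same source as the $3$-torsion which
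Bouc \cite{Bo} found in the homology of the matching complex on seven
points.

\begin{Lem}\label{n3}
If $\rho_3\leq1$ and $\chara(K)\neq3$, then $\rho_9\leq4$.
\end{Lem}
\begin{proof}
By \eqref{step} we have $\rho_4\leq2$, $\rho_5\leq3$, $\rho_8\leq4$ and
$\rho_9\leq5$. So we must show that $H_{9,14}=0$. Lemma \ref{product}(i) for
the pairs $(4,5)$ and $(1,4)$ gives
$$
H_{9,14}=H_{4,6}H_{5,8}=H_{4,6}H_{1,2}H_{4,6}.
$$
Let $V=KX_1$. Since $\rho_3\leq1$, the spaces $C_{2,4}=V^2$ and
$C_{3,5}=V\cdot KX_2$ consist of boundaries. Choose a linear section
$xy\mapsto[xy]$ of the surjection $\partial\colon KX_3\to V^2$, and let $W$
be the kernel of this surjection. For $x,y,z\in V$ the element
$$
\langle x,y,z\rangle=x[yz]-z[xy]
$$
is a cycle. The kernel of $V\otimes\bigwedge^2V\to\bigwedge^3V$ is spanned
by the tensors $x\otimes(x\wedge y)$, and $x[xy]=\langle x,x,y\rangle$.
Therefore the cycles in $C_{4,6}=V\cdot KX_3\oplus(KX_2)^2$ are spanned by
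$VW$, by $(KX_2)^2$ and by the elements $\langle x,y,z\rangle$.
Multiplication by $V$ maps the first two spaces to boundaries. Thus
$H_{9,14}$ is spanned by the classes $f(x_1,\ldots,x_7)$ of the cycles
$$
\langle x_1,x_2,x_3\rangle\,x_4\,\langle x_5,x_6,x_7\rangle
\qquad\text{with } x_1,\ldots,x_7\in V.
$$

For $x,y,z,u\in V$ we have
$$
x\langle y,z,u\rangle-u\langle x,y,z\rangle=xy[zu]-zu[xy]
=\partial([xy][zu]).
$$
So $f$ is invariant under the permutations $(1234)$ and $(4567)$ of its
arguments. These generate a transitive group of prime degree, and their
commutator is a $3$-cycle. By Jordan's theorem the group contains all even
permutations, in particular $(123)$. On the other hand,
$$
\langle x,y,z\rangle+\langle y,z,x\rangle+\langle z,x,y\rangle=0.
$$
Hence $3f=0$, and so $f=0$.
\end{proof}

The lower bounds come from the following models.

\begin{Lem}\label{examples}
Let $q$ be odd and $k\geq1$.
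\begin{enumerate}
\item There is a linear model with $\rho_q=1$ and $\rho_{k(q+1)}=2k$.
\item There is a linear model with $\rho_q=1$ and $\rho_{q+2}=3$.
\item If $\chara(K)=p>0$ and $q=2p-3$, then there is a linear model with
$\rho_q=1$ and $\rho_{k(q+1)+1}=2k+1$.
\end{enumerate}
\end{Lem}
\begin{proof}
Write $q=2c-1$. For (i) take $2k$ variables of homological degree $c$ and
the zero differential.

Now let $\ff$ be the free Lie algebra on generators $x_1,\ldots,x_g$ of
degree $1$. Let $\g$ be a quotient of $\ff$ by relations of degree $c+1$,
with enveloping algebra $U$. The Chevalley-Eilenberg algebra
$C=\bigwedge\g^\vee$ becomes a linear model if we place the dual of $\g_v$
in bidegree $(2v-1,2v)$. The part of degree $v$ of $H^h(\g)=\Ext_U^h(K,K)$
is then $H_{2v-h,2v}$. The least shifts in a minimal resolution increase
strictly. So for $h\geq2$ this space vanishes unless $v\geq c+h-1$, in which
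case $2v-h\geq2c$. Thus $\rho_q=1$. By \eqref{step} it remains to find
nonzero classes in the stated positions.

(ii): Let $\g=\ff/\ff_{>c}$. In degree $c+2$ the chain complex
$\bigwedge\ff$ is exact, and the kernel of $\bigwedge\ff\to\bigwedge\g$ is
the complex $\ff_1\otimes\ff_{c+1}\to\ff_{c+2}$. Hence $H_3(\g)_{c+2}$ is
the kernel of the latter map. By Witt's formula $\dim_K\ff_v\sim g^v/v$ as
$g\to\infty$, so this kernel is nonzero for large $g$. Then
$H_{q+2,q+5}\neq0$.

(iii): Here $c+1=p$, and we take $g=kp+1$. For a $p$-subset $\sigma$ of
$\{1,\ldots,g\}$ let $r_\sigma$ be the sum of the products of the $x_i$,
$i\in\sigma$, in all $p!$ orders. In characteristic $p$ one has
$({\rm ad}\,y)^{p-1}(x)=\sum_{i=0}^{p-1}y^ixy^{p-1-i}$, and polarizing this
identity shows that $r_\sigma\in\ff_p$. Let $\g$ be defined by the relations
$r_\sigma$.

Put $P=K[z_1,\ldots,z_g]/(z_1^2,\ldots,z_g^2)$ and
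$z_\sigma=\prod_{i\in\sigma}z_i$. In the free associative algebra over $P$
we have $(\sum_iz_ix_i)^p=\sum_\sigma z_\sigma r_\sigma$. So
$x\mapsto\sum_iz_ix_i$ defines a homomorphism $P[x]/(x^p)\to P\otimes U$ of
augmented $P$-algebras. It induces a homomorphism of $P$-algebras
$$
P\otimes\Ext_U(K,K)\to P\otimes\Ext_{K[x]/(x^p)}(K,K).
$$
Let $\alpha\in\Ext^1$ and $\beta\in\Ext^2$ be dual to the generator $x$ and
to the relation $x^p$. It is well known that $\alpha\beta^k\neq0$. The
classes $x_i^*$ and $r^*_\sigma$ dual to the generators and relations of $U$
are mapped to $z_i\alpha$ and $z_\sigma\beta$. Let
$\sigma_1,\ldots,\sigma_k$ be a partition of $\{1,\ldots,kp\}$ into
$p$-subsets. Then $x_g^*r^*_{\sigma_1}\cdots r^*_{\sigma_k}$ is mapped to
$z_1\cdots z_g\,\alpha\beta^k\neq0$. So this product is a nonzero class with
$h=2k+1$ and $v=kp+1$. Its homological degree in $C$ is $2v-h=k(q+1)+1$.
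\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We use \eqref{tau}. Note that $\tau_q(i)=i+1$ for $1\leq i\leq q$. Part
(iii) now follows from Corollary \ref{charfree} and Lemma \ref{examples}(i)
and (iii), since $\rho_i$ is nondecreasing in $i$.

The upper bound in (i) is Lemma \ref{n2}. It is attained by the model with
one variable in $X_1$, one variable in $X_2$ and zero differential.

For $q=3$ the bound \eqref{acibound} equals $i+\lceil i/2\rceil$ if
$i\equiv1\bmod4$, and $i+\lfloor i/2\rfloor$ otherwise. In characteristic
$3$ it is attained for all $i$ by (iii). Over any field it is attained for
$i=1$, and by Lemma \ref{examples}(ii) for $i=5$. If $\chara(K)\neq3$, then
Lemma \ref{n3} and \eqref{step} give $\rho_{4k+1}\leq2k$ for $k\geq2$.
Finally, the polynomial ring on one variable in $X_2$ is a linear model with
$\rho_i=\lfloor i/2\rfloor$ for all $i$. This proves (ii).
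\end{proof}

\begin{Rem}
Theorem \ref{aci}(i) is also optimal for all $3\leq a\leq b$, even among
Gorenstein algebras. Choose an odd $q\in\{b,b+1\}$ and apply Theorem
\ref{realize} with $n=a+b$ to the model of Lemma \ref{examples}(ii). Then
$t_a=a+1$, $t_b=b+1$ and $t_{a+b}=a+b+3$. So the summand $1$, which was
conjectured in \cite{ACI2} to be superfluous, is needed.
\end{Rem}

\begin{Rem}
Theorem \ref{main} concerns initial segments of the sequence of shifts. It
does not prescribe the number of variables, which is very large in our
construction. For $q\geq4$ formula \eqref{tau} reduces the computation of
$\tau_q(i)$ to a question about linear models, but we do not have a closed
formula for all $q$ and $i$.
\end{Rem}

\end{document}
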